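\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{thm}{section}
\def\pf{\noindent\emph{Proof: }}
\def\stop{\hfill$\square$\medskip}
\def\co{\colon\thinspace}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\CC}{\mathbb C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\hT}{\hat{\mathcal T}}
\newcommand{\ep}{\varepsilon}
\providecommand{\abs}[1]{\lvert #1\rvert}

\title[Gromov--Witten invariants and stable pairs]{Gromov--Witten invariants and stable pairs of log Calabi--Yau and log Fano 3--folds}
\author{Claude}
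\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the logarithmic MNOP conjecture, with primary insertions, for every projective log Calabi--Yau or log Fano 3--fold $(X,D)$, and more generally whenever $-(K_X+D)$ is nef and the dual complex of $D$ is orientable. In the Calabi--Yau case we obtain an equality of lagrangian cycles, as conjectured by Parker. The main step shows that curves falling into $D$ stop contributing once $X$ is deformed near all of its curves at once. Like Pardon's theorem for empty $D$, which we use, the proof applies the standard virtual classes to complex analytic families.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the following equality between two counts of curves in a smooth projective 3--fold $X$, relative to a simple normal-crossing divisor $D=\bigcup_j D_j$.
\begin{equation}\label{main}\GW^{\mu}=\PT^{\mu}\qquad\text{when }-q=e^{iu}\end{equation}
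The left side counts stable maps, and the right side counts stable pairs. Formula (\ref{main}) is the logarithmic MNOP conjecture of Maulik and Ranganathan \cite{MR2}, with primary insertions; for smooth $D$ it goes back to \cite{MNOP,PT}.

We prove (\ref{main}) for every log Calabi--Yau pair and every log Fano pair. More generally, Theorem \ref{nef thm} proves it whenever
\[L:=-(K_X+D)\]
is nef and the dual complex of $D$ is orientable. When $L$ is trivial, both sides determine lagrangian cycles in a holomorphic symplectic manifold, and Theorem \ref{CY thm} proves that these cycles are equal. This is the logarithmic form of Parker's conjecture in \cite{Plag}. The foundations used are set out in section \ref{assumptions}.

Let us explain the terms in (\ref{main}). Fix a curve class $\beta\neq0$. The \emph{contact data} $\mu$ is a list of positive integers $\mu_1,\dotsc,\mu_\ell$, with each $\mu_i$ assigned to a component $D_{j(i)}$, so that those assigned to $D_j$ add up to $D_j\cdot\beta$. Put $\abs\mu:=\sum_i\mu_i$. The expected complex dimension is
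\[\delta:=L\cdot\beta+\ell\ .\]
Let $Z$ be the Chow variety of $1$--cycles of class $\beta$, and let $E$ be any smooth projective logarithmic modification of $\prod_iD_{j(i)}$. A curve determines a point of $Z\times E$, consisting of its cycle and its contact points. We set
\[\GW^\mu:=(-iu)^{\delta}\sum_g u^{2g-2}[\mathcal M^\mu_g]\ ,\qquad
\PT^\mu:=\frac{(-q)^{K_X\cdot\beta/2}}{\prod_i\mu_i}\sum_nq^n[\mathcal P^\mu_n]\ .\]
Here $\mathcal M_g^\mu$ is the moduli stack of log stable maps,\footnote{Domains may be disconnected, no connected component is contracted, and the $\ell$ contact points are labeled. See \cite{GS,AC,Ran}.} and $\mathcal P_n^\mu$ is the moduli stack of log stable pairs with contact data $\mu$, recalled in section \ref{invariants}. Brackets indicate the pushforward of the virtual class to $H_{2\delta}(Z\times E;\mathbb Q)$.

Formula (\ref{main}) asserts that $\PT^\mu$ is the expansion of a rational function of $(-q)^{1/2}$, whose value at $e^{iu/2}$ is $\GW^\mu$. Primary insertions are pulled back from $Z$ and relative insertions are pulled back from $E$, so (\ref{main}) contains the numerical correspondence for all such insertions, odd and transcendental classes included.

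Invariants of pairs matter because they are the terms in gluing formulae. Parker's tropical gluing formula \cite{Pgf}, and its logarithmic counterparts \cite{Ran,MR2}, compute the invariants of a manifold from those of the pieces of a normal-crossing degeneration. In a degeneration with trivial relative canonical bundle, these pieces are log Calabi--Yau.

For nonempty $D$, earlier proofs of the correspondence use torus actions and degeneration. They cover local curves \cite{BP,OP,MPT}, toric 3--folds \cite{MOOP}, and various geometries built from these \cite{PP,Ob}. Maulik and Ranganathan \cite{MR3} prove it for all toric pairs, including those where $L$ is not nef. For empty $D$, Pardon \cite{Pardon} proves it whenever $-K_X$ is nef, adapting a strategy of Ionel and T.~Parker \cite{IP}. We use his theorem and the local curve calculation. We do not treat descendants or ideal sheaves.

An example shows the difficulty. Let $X\subset\mathbb P^4$ be a quartic, let $D$ be a smooth hyperplane section, and consider plane sections of $X$, with $\mu=(1,1,1,1)$. So $L$ is trivial and $\delta=4$. The contact points of these curves sweep out the collinear quadruples in $D^4$, a $4$--dimensional lagrangian. The curves themselves form a $6$--dimensional family. Its logarithmic compactification has a $5$--dimensional boundary, consisting of plane curves inside $D$ together with four collinear points. So the curves falling into $D$ already exceed the expected dimension, and the multiplicity of our lagrangian cannot be read from curves transverse to $D$. When $D$ is singular, curves can also break along tropical curves, with components hidden in torus bundles over the strata of $D$. Deforming $X$ does not make these hidden components unobstructed.

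Our proof has three steps. First, we build one finite-dimensional family which deforms $(X,D)$ near each of its curves. This uses Pardon's regluing and graph trick, and is in the spirit of the global Kuranishi charts of \cite{AMS}.

Second, we show that in this family the cycles and contact points fill out at most the expected dimension, and that those of curves falling into $D$ fill out less. This is the main new step. We control the hidden components with the residue theorem in place of transversality. The argument extends Parker's isotropy of contact points \cite{Plag}, and it pairs deformations with obstructions as in Behrend's lagrangian cone \cite{Behrend}.

Third, we remove the contact conditions by blowing up small discs in $D$, which reduces us to Pardon's theorem. Trading contact conditions for blowups is familiar from \cite{GPS,Bousseau}.

\subsection{Technical assumptions}\label{assumptions}
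Throughout, $L$ is nef, and intersections of components of $D$ are connected. The second condition can be arranged by blowing up strata.

By adjunction, each double curve of $D$ contains at most two triple points, so each edge of the dual complex lies in at most two triangles. We assume that the dual complex is \emph{orientable}: its triangles can be oriented so that two triangles with a common edge induce opposite orientations on it. This is automatic if $D$ has no triple points. It is automatic if $L$ is ample, because then no edge lies in two triangles. It also holds if $L$ has a section which is nonzero at all triple points, as is seen by taking residues of the inverse section. In particular, it holds for log Calabi--Yau pairs, meaning those with $L$ trivial.

The invariants in (\ref{main}) are algebraic, but our deformations of $X$ are not. We therefore use the standard moduli stacks, virtual classes and degeneration formula for complex analytic families, with Douady spaces \cite{Douady} in place of Hilbert and Quot schemes. The properties needed are listed as (F1)--(F3) in section \ref{invariants}. The sources cited there are written in the algebraic category, and we take their analytic versions as given without rewriting the constructions. Pardon's theorem rests on the same translation in the absolute case; see the remark following \cite[Theorem 1.7]{Pardon}. Our theorems should be read with this understanding.

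\subsection{Outline of paper}
Section \ref{broken section} introduces broken cycles, which underlie both log stable maps and log stable pairs, and states the results we quote. Section \ref{regluing section} constructs our family. The dimension bound is Proposition \ref{bound} in section \ref{dimension section}. Section \ref{cap section} compares the two invariants of the family, and section \ref{final section} deduces the theorems about $X$.

\section{Broken cycles}\label{broken section}

A \emph{family of pairs} is a holomorphic submersion of complex manifolds $\cX\longrightarrow B$ with $3$--dimensional fibers, together with a divisor having simple normal crossings relative to $B$. It need not be proper. We continue to write $D=\bigcup_jD_j$ for the divisor, and its strata will always be labeled by strata of $X$.

Let $\cZ$ be Barlet's space \cite{Barlet} of compact $1$--cycles in the fibers, and write $\abs z$ for the reduced support of a cycle $z$. Let $\cE\longrightarrow B$ be the family version of $E$. The notation $\cZ\times\cE$ always means the fiber-product over $B$.

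Write $\cT$ for the vertical log tangent bundle, and $\hT$ for the log tangent bundle of $\cX$. So $L=\det\cT$, and there is an exact sequence
\begin{equation}\label{tangent sequence}0\longrightarrow\cT\longrightarrow\hT\longrightarrow TB\longrightarrow0\ .\end{equation}
If $s_j$ is a local equation for $D_j$, the Euler field $\ep_j:=s_j\partial/\partial s_j$ is a canonical, nowhere-vanishing section of $\cT$ along $D_j$.

\subsection{Expansions}
The tropical part $\underline X$ is the union of the cones spanned by sets of $\ep_j$ whose divisors intersect. A vector in one of these cones defines a section of $\cT$ over the corresponding stratum.

Let $G\subset\underline X$ be a finite rational $1$--complex with integral vertices, each of whose unbounded edges, or \emph{legs}, is parallel to some $\ep_j$. The cone over $G$ defines an open subset of a toric modification of $\cX\times\CC$. Its fiber over $0$ is the \emph{expansion} $p\co Y_G\longrightarrow\cX$; see \cite{MR1,Ran}. Toric coordinates give the following description.
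\begin{itemize}
\item[(E1)] Each vertex $v$ gives a component $Y_v$, smooth over $B$, with disjoint smooth divisors $D_e$ for the edges $e$ at $v$. The complement of these divisors is a torus bundle over the open stratum whose cone has $v$ in its interior. Components are glued along the divisors of bounded edges.
\item[(E2)] The vertical and total log tangent bundles of $Y_v$ are $p^*\cT$ and $p^*\hT$. The Euler field of $D_e$ is the primitive vector $w$ pointing along $e$ away from $v$. So $TD_e=p^*\hT/w$, and this identification is the same from both ends of $e$.
\item[(E3)] Points $x_i$ in the divisors of legs parallel to $\ep_{j(i)}$ determine, holomorphically, a point of $\cE$. Rescaling $\CC$ gives a $\CC^*$--action on $Y_G$ which preserves this point and commutes with $p$. Up to an overall sign, its generator on $Y_v$ is $v$.
\end{itemize}

\begin{defn}[Broken cycle]\label{broken}
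A broken cycle over $b\in B$ consists of a compact $1$--cycle in the fiber over $b$ of each $Y_v$, with no component inside any $D_e$, and of points $x_1,\dotsc,x_\ell$ as in \textup{(E3)}, so that
\begin{enumerate}
\item for each bounded edge $e$, the two adjacent cycles cut out the same $0$--cycle on $D_e$;
\item the cycles cut out $\sum_i\mu_ix_i$ on the union of the divisors of legs;
\item $p$ contracts no connected component of the union of the cycles.
\end{enumerate}
Its image is the point $(z,x)\in\cZ\times\cE$, where $z$ is the pushforward by $p$ of the sum of the cycles, and $x$ is given by \textup{(E3)}.
\end{defn}

Write the sum of the cycles as $\sum_\alpha m_\alpha f_\alpha(C_\alpha)$, where $f_\alpha\co C_\alpha\longrightarrow Y_{v(\alpha)}$ is the normalization of an irreducible curve, and put $g_\alpha:=p\circ f_\alpha$. An \emph{end} is a point of $C_\alpha$ sent to some $D_e$. By (E2), $df_\alpha$ is a meromorphic $1$--form with values in $g_\alpha^*\cT$. Its only poles are simple poles at the ends, and its residue at an end of contact order $\kappa$ is $\kappa w$.

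Call $(z,x)\in\cZ\times\cE$ \emph{plain} if $z$ has no component in $D$, meets $D$ only at smooth points, and satisfies $z\cdot D=\sum_i\mu_ix_i$ with the $x_i$ distinct.

\begin{lemma}\label{balancing}
Suppose that a broken cycle has distinct points $x_i$, that the leg of each $x_i$ lies on a ray of $\underline X$, and that $z$ has no component in $D$. Then its image is plain.
\end{lemma}

\pf
The map $g_\alpha$ is constant whenever $v(\alpha)\neq0$. Fix $y\in D$. If $g_\alpha$ has constant value $y$, then $df_\alpha$ takes values in the fixed vector space $\cT_y$, so its residues add to zero. Add these relations with weights $m_\alpha$. Edges joining two nonzero vertices cancel by condition (1). The ends over $y$ of the curves in $Y_0$ have total weighted residue $\sum_j(z\cdot D_j)_y\,\ep_j$, so conditions (1) and (2) leave
\[\sum_{p(x_i)=y}\mu_i\,\ep_{j(i)}=\sum_j(z\cdot D_j)_y\,\ep_j\ .\]
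The divisor of a leg lying on the ray of $\ep_j$ maps isomorphically to the open stratum of $D_j$. So the points $p(x_i)$ are distinct smooth points of $D$, and the lemma follows.
\stop

\subsection{The two invariants}\label{invariants}
A log stable pair \cite{MR1,MR2} is a stable pair on an expansion, transverse to each $D_e$. It cuts out a finite subscheme of the smooth surface formed by the divisors of legs. The Nakajima cycle of $\mu$ is the closure of the set of $(\xi,x_1,\dotsc,x_\ell)$, where the $x_i$ are distinct points as in (E3) and $\xi$ is a subscheme with cycle $\sum_i\mu_ix_i$. The stack $\mathcal P_n^\mu$ parametrizes stable pairs of Euler characteristic $n$, together with a point of the Nakajima cycle over their subscheme. Its virtual class is the intersection, over the smooth relative Hilbert scheme, of the Nakajima cycle with the virtual class of stable pairs. As usual, we modify $\mathcal M_g^\mu$ and $\mathcal P_n^\mu$ logarithmically so that they map to $\cE$.

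We use the following standard properties, where $I$ stands for either $\GW$ or $\PT$. Homology of a noncompact space means Borel--Moore homology.
\begin{itemize}
\item[(F1)] For a family of pairs, each of $\mathcal M_g^\mu$ and $\mathcal P_n^\mu$ is proper over $\cZ\times\cE$. Each of their points is represented on an expansion, where its cycle is a broken cycle with the same image in $\cZ\times\cE$. See \cite{Ran,MR1,MR2}.
\item[(F2)] These stacks carry virtual classes of complex dimension $\dim B+\delta$, compatible with pullback of $B$ and with restriction to open subsets of $\cX$. We write $I^\mu(\cX)$ for the resulting series. Each of its coefficients is defined in the homology of the image of the corresponding stack.
\item[(F3)] For smooth $D$, these are the relative classes of \cite{Li,LW}; see also \cite{AMW}. If a family $\cX$ with empty divisor degenerates to $\cX_1$ and $\cX_2$ glued along a smooth divisor, then $I(\cX)$ specializes to
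\begin{equation}\label{gluing}\sum_\mu\frac{(-1)^\ell\prod_i\mu_i}{\abs{\Aut\mu}}\ \Delta^!\bigl(I^\mu(\cX_1)\times I^\mu(\cX_2)\bigr)\ .\end{equation}
The sum is over splittings of the curve class and over contact data up to reordering, and $\Delta$ matches the contact points.\footnote{For stable pairs, (\ref{gluing}) combines \cite{LW} with the decomposition of the diagonal of the Hilbert scheme into compositions of Nakajima cycles, with coefficients $(-1)^{\abs\mu-\ell}/(\abs{\Aut\mu}\prod_i\mu_i)$. That decomposition is an identity of cycles \cite{dCM}, so it respects supports.}
\end{itemize}

Say that two series of homology classes, one in $u$ and one in $(-q)^{1/2}$, \emph{correspond} if their pairings with every compactly supported cohomology class are related as in (\ref{main}). This property is preserved by proper pushforward, Gysin pullback and restriction to open subsets.

\begin{thm}[Pardon {\cite[Theorem 1.7]{Pardon}}]\label{Pardon}
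For any family of complex $3$--folds with empty divisor, proper or not, $\GW$ and $\PT$ correspond on the open set of cycles whose components all have nonnegative anticanonical degree.
\end{thm}

We also need one calculation. The \emph{cap} is the total space of $\mathcal O(-1)\oplus\mathcal O$ over $\mathbb P^1$, relative to one fiber. Its compact curves meet that fiber along a line $\Gamma$, and a cycle is determined by its contact points. Here $\delta=\ell$, so $I^\mu$ is a multiple of $[\Gamma^\ell]$. The multiple can be computed equivariantly. By \cite{BP} for stable maps, and \cite{OP} with \cite[section 5]{MPT} for stable pairs, it is the same nonzero rational function of $e^{iu/2}$ in both theories:
\begin{equation}\label{cap}I^\mu(\text{cap})=\prod_{k=1}^\ell\frac{(-1)^{\mu_k-1}}{2i\mu_k\sin(\mu_ku/2)}\ [\Gamma^\ell]\ .\end{equation}

\section{Regluing near all curves at once}\label{regluing section}

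\begin{defn}[Regular cycle]
A cycle $z$ over $b\in B$ is regular if $L$ has nonnegative degree on each component of $z$, and the connecting map of \textup{(\ref{tangent sequence})},
\[T_bB\longrightarrow H^1(\abs z,\cT)\ ,\]
is surjective.
\end{defn}

Define a \emph{lift} to be a meromorphic section of $\hT$ over $\abs z$, with poles only at smooth points, whose image in $T_bB$ is constant. The principal parts of a lift take values in $\cT$. The surjectivity above implies the following property of a regular cycle.
\begin{itemize}
\item[(R)] Given principal parts of $\cT$ at finitely many smooth points of $\abs z$, there is a lift with these principal parts and no other poles.
\end{itemize}

\begin{prop}\label{family}
There is a family of pairs $\cX$ over $B=\CC^N\times\mathbb D$, where $\mathbb D\subset\CC^r$ is a polydisc, and a continuous map $\iota\co Z\longrightarrow\CC^N$, with the following properties.
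\begin{enumerate}
\item Over $\CC^N\times0$, the family is an open subset $\mathcal U$ of $\CC^N\times(X,D)$, and $\mathcal U$ contains $\iota(z)\times\abs z$ for all $z\in Z$. As a real manifold with divisor, $\cX$ is $\mathcal U\times\mathbb D$.
\item The compact set $K:=\{(\iota(z),0,z)\}\subset\cZ$ has a neighborhood consisting of regular cycles.
\end{enumerate}
\end{prop}

\pf
\emph{Vector fields.} Embed $X$ in a projective space, and let $d$ be the degree of $\beta$. Containing a given irreducible curve imposes more than $m$ conditions on hypersurfaces of degree $m$, and curves of degree at most $d$ form a bounded family. So some hypersurface section $S=\{s=0\}$ of $X$ contains no such curve.

Let $H$ be the Hilbert scheme of $1$--dimensional subschemes $Y\subset X$ with degree at most $d$ and $\chi(\mathcal O_Y)\leq d$. Since $\chi(\mathcal O_Y)$ is bounded below in terms of $d$, $H$ is projective. Choose $h$ so that $H^1(Y,\cT(hS))=0$ for all $Y\in H$. The kernel of $\cT\rvert_Y\longrightarrow\cT(hS)\rvert_Y$ has finite length, so we get a surjection
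\begin{equation}\label{polar}H^0\bigl(Y\cap hS,\cT(hS)\bigr)\longrightarrow H^1(Y,\cT)\ .\end{equation}

Embed $Z$ in a projective space. Following Jouanolou, let $\tilde Z\subset\CC^N$ be the affine variety of rank-one idempotent matrices whose image is a point of $Z$. Let $\iota(z)$ be the orthogonal projection onto $z$. The supports of our cycles form a closed subvariety $\mathcal C\subset\tilde Z\times X$. Its intersection with $\tilde Z\times S$ is finite over $\tilde Z$, hence affine. By Siu's theorem \cite{Siu}, this intersection has a Stein neighborhood $W\subset\CC^N\times X$.

The pairs $(z,Y)\in Z\times H$ with $Y$ supported on $\abs z$ form a compact set. For each of them, Cartan's Theorem B gives finitely many sections of $\cT(hS)$ over $W$ whose restrictions over $\iota(z)$ span the left side of (\ref{polar}). By Nakayama's lemma, they also span it for nearby pairs. So finitely many sections $\xi_1,\dotsc,\xi_r$ work for all pairs.

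\emph{Regluing.} Choose a hermitian metric so that $\abs s$ is defined. For small $\epsilon>0$, the compact set $\mathcal C\rvert_{\iota(Z)}$ has a relatively compact neighborhood $\mathcal U\subset\CC^N\times X$ whose closure meets $\{\abs s\leq2\epsilon\}$ inside $W$. Let $\psi$ be a smooth function on $X$, equal to $1$ on $\{\abs s\leq\epsilon\}$ and supported in $\{\abs s<2\epsilon\}$. For $t$ in a small polydisc $\mathbb D$, flow for time one along the real vector field underlying $\psi\sum_kt_k\xi_k$. This defines an open embedding
\[\Phi\co\bigl(\mathcal U\cap\{\abs s>\epsilon/4\}\bigr)\times\mathbb D\longrightarrow\CC^N\times X\times\mathbb D\]
over $B$. It preserves each $D_j$, and it is holomorphic where $\abs s<\epsilon/2$.

Give $\cX:=\mathcal U\times\mathbb D$ the standard complex structure where $\abs s<\epsilon/2$, and the complex structure pulled back by $\Phi$ where $\abs s>\epsilon/4$. These agree on the overlap, and define a family of pairs satisfying (1). At $t=0$, the Kodaira--Spencer class of $\partial/\partial t_k$ is, up to sign, the \v Cech cocycle $\xi_k$. So by (\ref{polar}), the map
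\begin{equation}\label{KS}TB\longrightarrow H^1(Y,\cT)\end{equation}
is surjective at $(\iota(z),0)$ for every $Y\in H$ supported on $\abs z$.

\emph{Nearby cycles.} Fix $z\in K$. If cycles converge to $z$, any choice of their components subconverges to a nonzero subcycle of $z$. So a cycle $z'$ near $z$ has at most $d$ components, and $L$ has nonnegative degree on each. In particular, $\chi(\mathcal O_{\abs{z'}})\leq d$.

Apply Hironaka's flattening theorem \cite{Hironaka} to the reduced universal support over each irreducible component of $\cZ$ near $z$. Repeat over the proper analytic subset where the resulting fiber may differ from $\abs{z'}$, and continue by induction on dimension. We obtain a space $\cZ'$, proper over a neighborhood of $z$, carrying a flat family of subspaces of fibers of $\cX$. The points of $\cZ'$ where this subspace is $\abs{z'}$ are dense, and they surject onto our neighborhood.

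The subspaces at points over $z$ are flat limits of curves $\abs{z'}$. They are therefore supported on $\abs z$ and belong to $H$, so (\ref{KS}) is surjective for them. This surjectivity is an open condition on $\cZ'$, because top cohomology commutes with base change. By properness, it holds over a neighborhood of $z$.
\stop

From now on, $\cX$ is this family, and we replace $\cZ$ by a neighborhood of $K$ consisting of regular cycles of class $\beta$. Over $t=0$, $\cZ$ is open in $\CC^N\times Z$. By Tietze's theorem, the function $(c,z)\mapsto c-\iota(z)$ extends continuously to $\cZ$. Together with $t$, it defines a continuous map
\[\sigma\co\cZ\longrightarrow\CC^{N+r}\]
whose zero set is $K\cong Z$. Let $\sigma^!$ be cap product with the pullback of the generator of $H^{2(N+r)}(\CC^{N+r},\CC^{N+r}\setminus0)$. It takes the homology of a closed subset of $\cZ\times\cE$ to the homology of the part of that subset over $K$.

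\begin{lemma}\label{recover}
We have $\sigma^!I^\mu(\cX)=I^\mu(X)$. For each coefficient, this holds in the homology of the image of the corresponding moduli stack of $X$.
\end{lemma}

\pf
First pull back to $t=0$. By (F2), the result is the restriction of $[\CC^N]\times I^\mu(X)$ to a neighborhood of the graph of $\iota$. The homeomorphism $(c,z,x)\mapsto(c-\iota(z),z,x)$ preserves this product class, and turns the rest of $\sigma^!$ into pullback to $c=0$.
\stop

\section{The dimension bound}\label{dimension section}

Let $V$ be a connected complex manifold parametrizing broken cycles on a fixed expansion $Y_G$. We shall bound the rank of $V\longrightarrow\cZ\times\cE$. Replacing $V$ by $\CC^*\times V$, we may assume that the action in (E3) lifts to $V$.

It suffices to work at a general point of $V$. Near such a point the maps $f_\alpha$ and their ends vary holomorphically. Moreover, all coincidences persist, both among the images of the ends and the $x_i$, and among the curves $g_\alpha(C_\alpha)$. Fix such a point, over $b\in B$. Put $C:=\abs z$, and let $k\leq\ell$ be the number of distinct points among the $x_i$.

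Call a component of $C$ \emph{deep} if it is a double curve of $D$, and \emph{shallow} otherwise. Call a point of $C$ \emph{ordinary} if it is a smooth point, lies in the same open stratum as the generic point of its component, and is not the image of an end, of a contracted $C_\alpha$, or of a ramification point of some $g_\alpha$. All but finitely many points of $C$ are ordinary.

A tangent vector $a$ to $V$ has an image $\dot b\in T_bB$. It also gives local sections $a_\alpha$ of $g_\alpha^*\hT$, projecting to $\dot b$ and defined modulo $df_\alpha$ of log vector fields on $C_\alpha$. Because coincidences persist, these sections have two properties.
\begin{itemize}
\item[(V1)] The value of $a_\alpha$ in $\hT/w=TD_e$ is the same at all ends sent to a given point of $D_e$. At $x_i$, we write $\dot x_i$ for this value.
\item[(V2)] The image of $a_\alpha$ in $T_y\cX/T_yC$ is the same at all points over an ordinary point $y$. We call it the \emph{normal velocity}.
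\end{itemize}
The pullback by $g_\alpha$ of a lift with poles at ordinary points has these properties too, away from its poles. Define a \emph{variation} to be the sum of a tangent vector and such a lift, and call it \emph{vertical} if $\dot b=0$.

\begin{lemma}\label{residue}
Let $\Omega$ be a meromorphic section of $L^{-1}=\bigwedge^3\cT^*$ over $C$, which is regular and nonzero away from finitely many ordinary points. For vertical variations $a$ and $a'$,
\[\sum_i\mu_i\,\Omega(\dot x_i,\dot x_i',\ep_{j(i)})+\sum_\alpha m_\alpha\sum_y\Res_y\Omega(a_\alpha,a'_\alpha,df_\alpha)=0\ ,\]
where $y$ runs over the points of $C_\alpha$ lying over ordinary points.
\end{lemma}

\pf
The ambiguity in $a_\alpha$ and $a'_\alpha$ does not affect the meromorphic $1$--form $\Omega(a_\alpha,a'_\alpha,df_\alpha)$. Add the residue theorems for these forms, with weights $m_\alpha$. The residue at an end of contact order $\kappa$ is $\kappa\,\Omega(a_\alpha,a'_\alpha,w)$. The vectors $w$ at the two ends of a bounded edge are opposite, so by (V1) and Definition \ref{broken}, bounded edges contribute nothing. The legs contribute the first sum.
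\stop

\begin{prop}\label{bound}
The rank of $V\longrightarrow\cZ\times\cE$ is at most $\dim B+L\cdot\beta+k$. If the rank is $\dim B+\delta$, then a general point of $V$ has plain image.
\end{prop}

\pf
\emph{Step 1: a volume form.} We choose $\Omega$ as in Lemma \ref{residue}, with only simple zeros and poles, and with no zero on a deep component.

On a deep component, $L^{-1}$ is the bundle of $1$--forms with logarithmic poles at the triple points. The orientation of the dual complex picks a generator $d\log s_1\wedge d\log s_2\wedge d\log s_3$ at each triple point. A deep component with two triple points is rational, and carries a nowhere-vanishing section with these two values, because the orientations are compatible. Any other deep component is elliptic with no triple point, or rational with at most one. It then carries a section with no zeros, simple poles at ordinary points, and the required value. Deep components meet like coordinate axes, so these sections glue.

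Now allow simple poles at a large number of ordinary points on each shallow component. Our section then extends over $C$. A general extension has only simple zeros, at ordinary points.

Let $P$ and $Q$ be the sets of poles and zeros of $\Omega$. On each component of $C$, the number of poles minus the number of zeros is the degree of $L$.

\emph{Step 2: covectors at poles, and extra variations at zeros.} For $y\in P$ on a shallow component, choose a covector $n_y$ on $\hT_y$ which factors through $T_y\cX/T_yC$ and is nonzero on $\cT_y$. This is possible because the stratum of $y$ in its fiber has dimension at least $2$. Then $n_y$ kills $df_\alpha$ at all points over $y$. By (V2), $n_y(a_\alpha)$ has the same value $n_y(a)$ at all of these points.

For a pole on a deep component, treat each point $y$ over it separately: choose a covector $n_y$ on $\hT$ which kills $df_\alpha$ at $y$ and is nonzero on $\cT$. Let $P'$ be the set indexing all of our covectors. Since $L$ has nonnegative degree on each component of $z$,
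\begin{equation}\label{degree}\abs{P'}-\abs Q=\sum_{C'\text{ shallow}}L\cdot C'+\sum_{g_\alpha(C_\alpha)\text{ deep}}\deg g_\alpha^*L\ \leq\ L\cdot\beta\ .\end{equation}

For each $y\in Q$, use (R) to choose a lift $\zeta_y$ whose only pole is a simple pole at $y$, with residue nonzero in $T_y\cX/T_yC$. Let
\[U:=TV\oplus\bigoplus_{y\in Q}\CC\zeta_y\ .\]
Each element of $U$ defines a variation. Define a linear map
\[\Psi\co U\longrightarrow T_bB\oplus\CC^{P'}\ ,\qquad\Psi(a):=\bigl(\dot b,(n_y(a))_{y\in P'}\bigr)\ .\]
For vertical $a$, define a meromorphic $1$--form on $C$, with values in $\cT^*$, by taking traces along the nonconstant $g_\alpha$.
\[\theta_a:=\sum_\alpha m_\alpha\tr\Omega(a_\alpha,\,\cdot\,,df_\alpha)\]
We shall estimate the steps in the following filtration of $U$.
\[U_1:=\ker\Psi\ ,\qquad U_2:=\{a\in U_1:\dot x_i=0\text{ for all }i\}\ ,\qquad U_3:=\{a\in U_2:\theta_a=0\}\]

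In every use of Lemma \ref{residue} below, the points over $Q$ contribute nothing. Indeed, both variations have at most a simple pole there, with residue a multiple of that of $\zeta_y$. So their wedge product has at most a simple pole, which the zero of $\Omega$ cancels.

At a pole of $\Omega$, if $a\in U_1$, then $a_\alpha$ and $df_\alpha$ lie in the $2$--dimensional kernel of $n_y$ on $\cT$. So the points over $P$ contribute
\begin{equation}\label{pole terms}\sum_{y\in P'}r_y(a)\,n_y(a')\end{equation}
for some linear functions $r_y$ on $U_1$, provided that $a'$ is regular over $P$.

\emph{Step 3: $\dim U_1/U_2\leq k$.} For $a,a'\in U_1$, (\ref{pole terms}) vanishes. So Lemma \ref{residue} gives
\[\sum_i\mu_i\,\Omega(\dot x_i,\dot x_i',\ep_{j(i)})=0\ .\]
The left side is a symplectic form on the $2k$--dimensional space of vertical velocities of the distinct contact points. So $U_1/U_2$ embeds as an isotropic subspace.

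\emph{Step 4: $\dim U_2/U_3\leq\dim\operatorname{coker}\Psi$.} Let $R$ consist of one ordinary point on each component of $C$, away from $P$ and $Q$. For $a\in U_2$ and a lift $\eta$ with poles only in $R$, let $\langle\theta_a,\eta\rangle$ be the sum of the residues at $R$ of $\theta_a$ applied to the principal parts of $\eta$.

Since $C\setminus R$ is affine, (\ref{tangent sequence}) splits over it. So we can choose lifts $\eta(\dot b)$ with poles only in $R$, projecting to $\dot b$ and depending linearly on $\dot b$. For $a\in U_2$, define a linear function on $T_bB\oplus\CC^{P'}$ by
\[\lambda_a(\dot b,c):=\sum_{y\in P'}r_y(a)\bigl(c_y-n_y(\eta(\dot b))\bigr)-\langle\theta_a,\eta(\dot b)\rangle\ .\]
Given any $a'\in U$, apply Lemma \ref{residue} to $a$ and the vertical variation $a'-\eta(\dot b')$. The first sum vanishes because $\dot x_i=0$, and what remains is $\lambda_a(\Psi(a'))=0$. So $a\mapsto\lambda_a$ is a linear map from $U_2$ to the dual of $\operatorname{coker}\Psi$. We must show that its kernel lies in $U_3$.

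Suppose that $\lambda_a=0$. Then all $r_y(a)$ vanish, and so do all $\langle\theta_a,\eta(\dot b)\rangle$. For a vertical lift $\eta$ with poles only in $R$, Lemma \ref{residue} now gives $\langle\theta_a,\eta\rangle=0$. Therefore $\langle\theta_a,\eta\rangle=0$ for every lift with poles only in $R$. By (R), the principal parts of such lifts are arbitrary, so $\theta_a$ vanishes to infinite order at $R$. Hence $\theta_a=0$.

\emph{Step 5: $U_3$ lies in $TV$, and maps to zero in $\cZ\times\cE$.} Let $a\in U_3$. We claim that its normal velocity vanishes on every component $C'$ of $C$.

If $C'$ is not in $D$, only one $C_\alpha$ maps onto $C'$, and it does so birationally. So $\theta_a=0$ says that $a_\alpha$ is tangent to $C'$. If $C'$ is shallow and lies in $D_j$, then $\Omega(\,\cdot\,,\ep_j,\,\cdot\,)$ is a nondegenerate $2$--form on the vertical tangent space of $D_j$ at general points of $C'$. By (V2), $\theta_a(\ep_j)$ is the contraction of this form with the normal velocity, restricted to $C'$ and multiplied by the multiplicity of $C'$ in $z$. So the normal velocity vanishes. If $C'$ is deep, the claim holds because $\cT$ is tangent to double curves.

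The normal velocity of $\zeta_y$ has a pole at $y$, so $a$ involves no $\zeta_y$, and $a\in TV$. Local coordinates on $\cZ$ are given by coordinates on $B$ and symmetric functions of the intersections of a cycle with slices. Their derivatives along $a$ vanish, because $\dot b$ and the normal velocity do. Also $\dot x_i=0$, so $a$ maps to zero in $\cZ\times\cE$.

Steps 3 and 4 give $\dim U/U_3\leq\dim B+\abs{P'}+k$. Together with (\ref{degree}), this gives
\[\dim TV/U_3\leq\dim B+\abs{P'}-\abs Q+k\leq\dim B+L\cdot\beta+k\ ,\]
which proves our first assertion.

\emph{Step 6: the case of equality.} Suppose that the rank is $\dim B+\delta$. Then $k=\ell$, and $U_3$ is the whole kernel of the derivative of $V\longrightarrow\cZ\times\cE$. So $U_3$ contains the generator $\rho$ of the $\CC^*$--action, which has $\rho_\alpha=v(\alpha)$. The condition $\dot x_i=0$ says that the leg of $x_i$ lies on a ray.

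Suppose that a component $C'$ of $C$ lies in $D$, and put
\[\bar v:=\sum_{g_\alpha(C_\alpha)=C'}m_\alpha\deg(g_\alpha)\,v(\alpha)\ .\]
The vertices in this sum are interior to one cone of $\underline X$, so $\bar v\neq0$. Modulo the span of that cone, each $df_\alpha$ is pulled back from the derivative $\tau$ of the inclusion of $C'$.

If the cone is a ray, it follows that $\theta_\rho=\Omega(\bar v,\,\cdot\,,\tau)\neq0$ on $C'$. If the cone is $2$--dimensional, choose $\xi$ in its span independent of $\bar v$; then $\theta_\rho(\xi)=\Omega(\bar v,\xi,\tau)\neq0$. Both cases contradict $\rho\in U_3$. So $z$ has no component in $D$, and Lemma \ref{balancing} shows that the image is plain.
\stop

\begin{prop}\label{cycles}
The closure of the set of plain points in $\cZ\times\cE$ is analytic, of dimension at most $\dim B+\delta$. Let $T$ run over its irreducible components of dimension $\dim B+\delta$. Then
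\begin{equation}\label{decomposition}\GW^\mu(\cX)=\sum_T\GW_T\,[T]\ ,\qquad\PT^\mu(\cX)=\sum_T\PT_T\,[T]\end{equation}
for some numerical series $\GW_T$ and $\PT_T$. Each coefficient of these equations holds in the homology of the image of the corresponding moduli stack.
\end{prop}

\pf
Each of the following defines a closed analytic subset: $z$ has a component in $D$; $z$ meets a double curve; two $x_i$ coincide. Outside these subsets, $(z,x)$ is plain exactly when $z$ meets $D$ at each $x_i$ with multiplicity at least $\mu_i$. In a local chart of $\cZ$, this is the vanishing of the first $\mu_i$ Taylor coefficients of the norm of an equation of $D$, for all nearby projections of $z$ to a disc. So the plain points are locally a difference of two analytic sets, and their closure is analytic. They are images of broken cycles on the expansion given by the rays of $\underline X$, so Proposition \ref{bound} bounds their dimension.

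By (F1), the image of each moduli stack is a closed analytic set consisting of images of broken cycles. There are countably many $G$, and the broken cycles on each $Y_G$ are parametrized by countably many manifolds $V$. By Proposition \ref{bound}, each $V$ either maps into the closure of the plain points, or maps with rank less than $\dim B+\delta$. So the image of our stack has dimension at most $\dim B+\delta$, and its components of that dimension are among the $T$. By (F2), the pushforward of the virtual class is a combination of the fundamental classes of these components.
\stop

\section{Capping off contact points}\label{cap section}

\begin{prop}\label{coefficients}
For all contact data $\mu$ and every $T$ in \textup{(\ref{decomposition})}, the series $\GW_T$ and $\PT_T$ correspond.
\end{prop}

\pf
The length of contact data is at most $D\cdot\beta$, so we may use downward induction on $\ell$. Assume that $\GW^{\mu'}(\cX)$ and $\PT^{\mu'}(\cX)$ correspond for all $\mu'$ longer than $\mu$.

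Let $(z,x)$ be a general point of $T$, so $(z,x)$ is plain. After shrinking $B$, choose disjoint neighborhoods of the $x_i$ in $D$, each the product of $B$ with a bidisc centered at $x_i$. Delete the rest of $D$ from $\cX$. Replace $\cZ$ by a neighborhood of $z$ so small that
\begin{itemize}
\item every cycle meets the $i$th bidisc with total multiplicity $\mu_i$;
\item the plain points with $x_i$ in the $i$th bidisc form a smooth open subset of $T$.
\end{itemize}

In each bidisc, take the graph of a polynomial of degree less than $\abs\mu$ with small coefficients. Let $\Pi$ be the polydisc of all these coefficients, and for $c\in\Pi$, let $\Gamma_c\subset D$ be the union of the graphs. Consider the closed analytic set
\[\Theta:=\{(z',c)\in\cZ\times\Pi\text{ so that }\abs{z'}\cap D\subset\Gamma_c\}\ .\]
By Proposition \ref{cycles}, the cycles meeting $D$ in exactly $k$ points form a set of dimension at most $\dim B+L\cdot\beta+k$. Requiring $\Gamma_c$ to contain $k$ distinct points is either impossible or $k$ independent conditions on $c$. Therefore,
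\begin{equation}\label{Theta}\dim\Theta\leq\dim B+\dim\Pi+L\cdot\beta\ .\end{equation}

Blow up $\Gamma_c$ to obtain a family $\cX^+$ over $B\times\Pi$, and regard it as having empty divisor. Consider the cycles in $\cX^+$ which project into $\cZ$ and have degree zero on the strict transform $D^+$ of $D$. Because $D^+$ contains no compact curve in a fiber, these cycles are disjoint from $D^+$. So they map to $\Theta$, by a proper map $\pi$. The pullback of $K_\cX+D$ is $K_{\cX^+}+D^+$, so all their components have nonnegative anticanonical degree. By Theorem \ref{Pardon}, $\pi_*\GW(\cX^+)$ and $\pi_*\PT(\cX^+)$ correspond.

Now deform $\cX$ to the normal cone of $D$, and blow up $\Gamma_c$ inside the strict transform of $D\times\CC$. This degenerates $\cX^+$ to the union of $\cX$ with the blowup of $D\times\mathbb P^1$ along $\Gamma_c\times\infty$. Our curves again miss $D^+$, and the complement of $D^+$ in the second piece is, near its compact curves, a copy of the cap for each bidisc. All the moduli stacks in this degeneration are proper over $\Theta\times\CC$, so (\ref{gluing}) and (\ref{cap}) give the following identity in the homology of $\Theta$.
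\begin{equation}\label{blowup}\pi_*I(\cX^+)=\sum_{\mu'}\frac{F_{\mu'}}{\abs{\Aut\mu'}}\ \pi_*\Gamma^!\bigl(I^{\mu'}(\cX)\times[\Pi]\bigr)\end{equation}
Here $\Gamma^!$ constrains every contact point to lie on $\Gamma_c$, the map $\pi$ on the right forgets the contact points, and
\[F_{\mu'}:=\prod_k\frac{(-1)^{\mu'_k}}{2i\sin(\mu'_ku/2)}\]
is the same nonzero rational function for $I=\GW$ and $I=\PT$.

Each bidisc contains a contact point, so every $\mu'$ contributing to (\ref{blowup}) is either $\mu$ or longer than $\mu$. The longer terms correspond by induction, so the terms with $\mu'=\mu$ correspond too. In those terms, the $\abs{\Aut\mu}$ ways of assigning contact points to bidiscs contribute equally. They therefore equal $F_\mu\GW_T[T^+]$ and $F_\mu\PT_T[T^+]$, where $T^+$ is the set of $(z',x',c)\in T\times\Pi$ with each $x'_i$ on the $i$th graph.

The manifold $T^+$ injects into $\Theta$, and its dimension is
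\[\dim B+\delta+\dim\Pi-\ell=\dim B+\dim\Pi+L\cdot\beta\ .\]
By (\ref{Theta}), $[T^+]$ is a nonzero top-dimensional cycle in $\Theta$, so some compactly supported class pairs nontrivially with it. Pairing with this class and dividing by $F_\mu$ completes the induction.
\stop

\section{The correspondence}\label{final section}

\begin{thm}\label{nef thm}
Let $X$ be a smooth projective $3$--fold, and let $D$ be a simple normal-crossing divisor with $-(K_X+D)$ nef and with orientable dual complex. For every curve class $\beta\neq0$ and all contact data $\mu$, the series $\PT^\mu$ is the expansion of a rational function of $(-q)^{1/2}$ with values in $H_{2\delta}(Z\times E;\mathbb Q)$, and
\[\GW^\mu=\PT^\mu\qquad\text{when }(-q)^{1/2}=e^{iu/2}\ .\]
In particular, this holds for all log Calabi--Yau pairs and all log Fano pairs.
\end{thm}

\pf
Apply $\sigma^!$ to (\ref{decomposition}). The contact points of a plain point lie on its cycle, so the closure of the plain points is proper over $\cZ$. As $K$ is compact, only finitely many $T$ have points over $K$. Lemma \ref{recover} therefore gives finite sums
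\begin{equation}\label{finite}\GW^\mu=\sum_T\GW_T\,\sigma^![T]\ ,\qquad\PT^\mu=\sum_T\PT_T\,\sigma^![T]\ .\end{equation}
The same homology classes appear in both sums, and their coefficients correspond by Proposition \ref{coefficients}.
\stop

Because $u^{-\delta}\GW^\mu$ is even in $u$, it follows that inverting $(-q)^{1/2}$ multiplies the rational function $\PT^\mu$ by $(-1)^\delta$.

Now suppose that $(X,D)$ is log Calabi--Yau, with logarithmic volume form $\Omega$. The interior of $E$ is a product of open strata of the $D_{j(i)}$, and carries the holomorphic symplectic form $\sum_i\mu_i\Res_{D_{j(i)}}\Omega$. A \emph{lagrangian cycle} is a linear combination of closures of lagrangian subvarieties of this interior. For stable maps, the first assertion below is due to Parker \cite{Plag}.

\begin{thm}\label{CY thm}
For a projective log Calabi--Yau $3$--fold, the virtual classes of $\mathcal M_g^\mu$ and $\mathcal P_n^\mu$ push forward to canonical lagrangian cycles in $E$. For fixed $\beta$ and $\mu$, only finitely many lagrangians occur. The multiplicity of each in $\PT^\mu$ is a rational function of $(-q)^{1/2}$, whose value at $e^{iu/2}$ is its multiplicity in $\GW^\mu$.
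\end{thm}

\pf
Lemma \ref{residue} does not use regularity, so we may apply it with $B$ a point and $\Omega$ our volume form. For tangent vectors to $V$, the second sum vanishes. So the velocities $(\dot x_i)$ form an isotropic subspace, of dimension at most $\ell$. If the leg of some $x_i$ does not lie on a ray, the $\CC^*$--action gives a nonzero velocity which maps to zero in $E$.

It follows from (F1) that the image in $E$ of each moduli stack has dimension at most $\ell$, and that its $\ell$--dimensional components are closures of lagrangians. Since $\delta=\ell$, any class of degree $2\delta$ in the homology of this image is a unique lagrangian cycle.

By Lemma \ref{recover} and Proposition \ref{cycles}, each coefficient of (\ref{finite}) holds in the homology of the image of the corresponding moduli stack. So for each $T$ which occurs, $\sigma^![T]$ pushes forward to a lagrangian cycle $\Lambda_T$ depending only on $T$. Our two series of lagrangian cycles are then the finite sums $\sum_T\GW_T\Lambda_T$ and $\sum_T\PT_T\Lambda_T$, and Proposition \ref{coefficients} completes the proof.
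\stop

\end{document}
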